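\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\HH{\mathbb H}\def\LL{\mathbb L}\def\cN{\mathcal N}
\def\cx{\preceq}

\title{Transience of the Edge Reinforced Random Walk with unit weights on $\Z^3$, and its critical weight in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Edge Reinforced Random Walk of Coppersmith and Diaconis, in which every edge has initial weight $1$, is transient on $\Z^d$ for every $d\geq3$. Transience was previously known only for sufficiently large initial weights. We also prove that the critical initial weight on $\Z^d$ is asymptotic to $\sqrt\pi/(\Gamma(1/4)^2d)$ as $d\to\infty$. Both proofs start from the factorization of the martingale $\psi$ into independent Inverse Gaussian variables on one-dimensional graphs. On a general graph we replace it by an inequality for the convex order, which can be iterated along signed flows.
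\end{abstract}

\section{Introduction}

The subject of this paper is the phase transition of the Edge Reinforced Random Walk (ERRW) on $\Z^d$. Give each edge $e$ of a locally finite graph an initial weight $a_e>0$. At each step, the ERRW crosses one of the edges at its current position, chosen with probability proportional to
$$a_e+\#\{\text{earlier crossings of }e\text{, in either direction}\}.$$
The original model of Coppersmith and Diaconis \cite{CD} has $a_e=1$. The question whether this walk is recurrent or transient on $\Z^d$ goes back to Diaconis in the 1980s (see \cite{Pem,Survey}).

For constant weights $a_e=a$, the walk is recurrent when $d=1$ \cite{Pem} and when $d=2$ \cite{MR,SZ}. In \cite{ST}, Sabot and Tarrès related the ERRW to the Vertex Reinforced Jump Process (VRJP) and to the supersymmetric model $\mathbb H^{2|2}$, and they deduced recurrence in every dimension for small $a$. Angel, Crawford and Kozma gave another proof in \cite{ACK}. In \cite{DST}, Disertori, Sabot and Tarrès proved transience for $d\geq3$ and large $a$, by adapting the multiscale analysis of \cite{DSZ}. In \cite{Pou}, Poudevigne showed that the two phases are separated by a single critical value $a_c(d)\in(0,\infty)$. The argument of \cite{DST} is perturbative around $a=\infty$. To our knowledge, the walk with $a=1$ was not known to be transient in any dimension, and it was not known whether $a_c(d)$ tends to $0$.

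Our starting point is the work of Rapenne and Sabot \cite{RS} on the random potential $\beta$ of the VRJP. They build this potential on one-dimensional graphs from independent Inverse Gaussian variables. On the half-line, the martingale $\psi$ which governs transience is then the product of these variables, and this yields its scaling limit. We use the same factorization on graphs with cycles, after cutting vertices into leaves. Our results are the following.
\begin{itemize}
\item We prove a transport inequality for linear combinations of the values of $\psi$. A coefficient of either sign can be moved across an edge, at the cost of an independent Inverse Gaussian factor.
\item We show that the ERRW on $\Z^d$, $d\geq3$, is transient whenever all initial weights are at least $1$. This completes the answer to Diaconis' question for the original walk.
\item We show that $d\,a_c(d)$ converges to $\sqrt\pi/\Gamma(1/4)^2=0.1348\ldots$
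\end{itemize}

Several ingredients come from other works. The monotonicity of $\psi$ under the merging of vertices is due to Poudevigne \cite{Pou}, and we include a short proof of the form that we need. The Inverse Gaussian structure on trees goes back to Davis and Volkov \cite{DV}. In \cite{BLPS}, $\psi$ is studied on a half-space as a polymer partition function, in order to obtain moment bounds inside the weak disorder phase. Our use of moments of order slightly above $1$ in high dimension is borrowed from directed polymers \cite{ED}.

\section{Context and statement of the results}

\subsection{General notation}

We write $\mathrm{Gamma}(a)$ for the law with density $x^{a-1}e^{-x}/\Gamma(a)$. For $w>0$, a variable $A$ has the Inverse Gaussian law $IG(1,w)$ if $\ln A$ has density $\sqrt{w/2\pi}\,e^{-u/2-w(\cosh u-1)}$. Then
\begin{equation}\label{IG}
\E[A]=1,\qquad \E[A^2]=1+1/w,\qquad \E[A^t]=\E[A^{1-t}]\quad(t\in\R).
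\end{equation}
We set $I(w)=\E[A^{1/2}]$ and $I(0)=0$. The substitution $y=2\sqrt w\sinh(u/2)$ gives
\begin{equation}\label{defI}
I(w)=\sqrt{\frac w{2\pi}}\int_\R e^{-w(\cosh u-1)}du=\frac1{\sqrt{2\pi}}\int_\R\sqrt{\frac{4w}{4w+y^2}}\,e^{-y^2/2}dy .
\end{equation}
Thus $I$ is continuous, increasing, bounded by $1$ and concave, hence subadditive. If $R\geq0$ has mean $1$ and $0<s\leq1$, Jensen's inequality under the measure $R\,d\P$ gives
\begin{equation}\label{jensen}
\E[R^{1+s}]\leq\E[R^2]^s .
\end{equation}
For integrable random vectors, $X\cx Y$ means that $\E[\Phi(X)]\leq\E[\Phi(Y)]$ for every convex function $\Phi$. The Euclidean norm is denoted by $|\cdot|$.

\subsection{The random potential $\beta$ and the field $\psi$}

A \emph{network} $\cN=(V,W,\eta)$ consists of a finite set $V$, a symmetric matrix $W$ with non-negative entries and a vector $\eta\in\R_+^V$. We regard $\eta_i=W_{i,\delta}$ as the weight of an edge from $i$ to an extra vertex $\delta$. Parallel edges are allowed, and their weights add. The network is \emph{connected} if each vertex is joined to $\delta$ by a path of edges of positive weight. A \emph{subnetwork} is obtained by lowering weights and deleting vertices of $V$. We write $\cN\setminus U$ for the result of deleting the vertices of $U$ and their edges.

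Let $H=2\,\mathrm{diag}(\beta)-W$ and $G=H^{-1}$. By \cite{STZ,LW,SZ},
\begin{equation}\label{nu}
\nu_V^{W,\eta}(d\beta)=\mathbf 1\{H\text{ is positive definite}\}\Big(\frac2\pi\Big)^{|V|/2}
e^{-\frac12\langle\mathbf 1,H\mathbf 1\rangle-\frac12\langle\eta,G\eta\rangle+\langle\eta,\mathbf 1\rangle}\frac{d\beta}{\sqrt{\det H}}
\end{equation}
is a probability measure. For $\beta$ with this law, the \emph{field} $\psi=\psi^{\cN}$ of the network is defined by $\psi=G\eta$ on $V$ and $\psi(\delta)=1$. The diagonal of $W$ only translates $\beta$, so it has no effect on the law of $H$ or of $\psi$.

If $\Lambda$ is a finite subset of an infinite connected weighted graph, the \emph{network of $\Lambda$} is obtained by identifying all other vertices with $\delta$. It is connected. Its field is denoted by $\psi^\Lambda$ and equals $1$ outside $\Lambda$.

The VRJP with weights $W$ jumps from $i$ to $j$ at rate $W_{i,j}(1+\ell_j)$, where $\ell_j$ is the time already spent at $j$. We need three known facts about it.

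\begin{prop}\label{known}
\begin{enumerate}[(i)]
\item (Theorem 1 in \cite{ST}.) The ERRW with initial weights $(a_e)$ has the law of the jump chain of the VRJP with independent random weights $W_e\sim\mathrm{Gamma}(a_e)$.
\item (Theorem 2 in \cite{ST}, Theorem 3 in \cite{STZ}.) On a connected network, the jump chain of the VRJP started at $\delta$ has the annealed law of the random walk with conductances $W_{i,j}\psi(i)\psi(j)$.
\item (Theorem 1 in \cite{SZ}.) On an infinite, connected, locally finite graph with positive weights, let $\Lambda_n\ni o$ be finite connected sets increasing to the whole graph. The variables $\psi^{\Lambda_n}(o)$ can be coupled to form a martingale. The VRJP from $o$ is a.s.\ recurrent if and only if the limit of this martingale is a.s.\ zero. It is a.s.\ transient if and only if the limit is a.s.\ positive.
\end{enumerate}
\end{prop}

When the weights are random, $\P$ and $\E$ include the average over the weights.

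\subsection{A transport inequality}

On a path which ends at $\delta$, the value of $\psi$ at a vertex is the product of independent variables $A_e\sim IG(1,W_e)$ over the edges between that vertex and $\delta$ (see Section 5 of \cite{RS}). The next statement is our substitute for this formula on other graphs.

\begin{prop}\label{transport}
Let $\cN$ be a connected network. Let $B\subset V$ contain no two adjacent vertices, and suppose that $\cN\setminus B$ is connected. To each edge $(v,j)$ with $v\in B$ attach a real number $\sigma_{v,j}$, and put $\lambda(v)=\sum_j\sigma_{v,j}$. Then
$$\sum_{v\in B}\lambda(v)\psi^{\cN}(v)\ \cx\ \sum_{v\in B}\sum_j\sigma_{v,j}\,A_{v,j}\,\psi^{\cN\setminus B}(j),$$
where the variables $A_{v,j}\sim IG(1,W_{v,j})$ and the field $\psi^{\cN\setminus B}$ are all independent.
\end{prop}

\subsection{Transience of the walk with unit weights}\label{sub:unit}

\begin{thm}\label{thm1}
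Let $d\geq3$ and suppose that $a_e\geq1$ for every edge $e$ of $\Z^d$. Then the ERRW on $\Z^d$ is almost surely transient.
\end{thm}

Together with the results in dimensions $1$ and $2$ quoted above, this gives the analogue of Pólya's theorem.

\begin{cor}
The ERRW on $\Z^d$ with all initial weights equal to $1$ is a.s.\ recurrent if $d\leq2$ and a.s.\ transient if $d\geq3$.
\end{cor}

Let $g=1.516386\ldots$ be the expected number of visits to the origin of the simple random walk on $\Z^3$, time $0$ included \cite{Wat}. The same proof gives an explicit threshold for the VRJP.

\begin{prop}\label{vrjp}
Let $d\geq3$. The VRJP on $\Z^d$ with constant weight $w>g/3=0.5054\ldots$ is almost surely transient.
\end{prop}

\subsection{The critical weight in high dimension}

\begin{thm}\label{thm2}
The critical initial weight of the ERRW on $\Z^d$ satisfies
$$\lim_{d\to\infty}d\,a_c(d)=\frac{\sqrt\pi}{\Gamma(1/4)^2}.$$
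\end{thm}

The lower bound comes from a criterion which holds in every dimension. Put $J(a)=\E[I(W)]$ for $W\sim\mathrm{Gamma}(a)$.

\begin{prop}\label{rec}
If $(2d-1)J(a)<1$, the ERRW on $\Z^d$ with constant initial weight $a$ is almost surely recurrent.
\end{prop}

\begin{rem}
Proposition \ref{rec} is a self-avoiding path bound of the kind used in \cite{DS,ST,CZ}. By the criterion of \cite{LP}, the equation $(2d-1)J(a)=1$ gives the critical weight on the regular tree of degree $2d$. Theorem \ref{thm2} therefore says that $\Z^d$ and this tree have asymptotically the same critical weight. We do not prove the corresponding statement for the VRJP with constant weights.
\end{rem}

\subsection{Organisation of the paper}
\begin{itemize}
\item Section \ref{s:back} collects the known properties of $\nu_V^{W,\eta}$ that we use.
\item Section \ref{s:prel} contains the comparison lemmas and the proof of Proposition \ref{transport}.
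\item Theorem \ref{thm1} and Proposition \ref{vrjp} are proved in Section \ref{s:three}.
\item Sections \ref{s:tree} and \ref{s:high} prove Proposition \ref{rec} and Theorem \ref{thm2}. They do not rely on Section \ref{s:three}.
\end{itemize}

\section{Background on the $\beta$-potential}\label{s:back}

For $U\subset V$ we write $U^c=V\setminus U$ and $G_U=(H_{U,U})^{-1}$.

\begin{prop}[Lemma 5 in \cite{SZ}; see also \cite{LW}]\label{restr}
Let $\beta\sim\nu_V^{W,\eta}$ and $U\subset V$.
\begin{enumerate}[(i)]
\item The law of $\beta_U$ is $\nu_U^{W_{U,U},\hat\eta}$, with $\hat\eta=\eta_U+W_{U,U^c}\mathbf 1$.
\item Given $\beta_U$, the law of $\beta_{U^c}$ is $\nu_{U^c}^{\check W,\check\eta}$, with
$$\check W=W_{U^c,U^c}+W_{U^c,U}G_UW_{U,U^c},\qquad\check\eta=\eta_{U^c}+W_{U^c,U}G_U\eta_U.$$
\end{enumerate}
\end{prop}

Solving $H\psi=\eta$ by blocks shows that $\psi_{U^c}$ is the field of the network $\check\cN=(U^c,\check W,\check\eta)$, and that
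\begin{equation}\label{schur}
\psi_U=G_U\big(\eta_U+W_{U,U^c}\psi_{U^c}\big).
\end{equation}
We also use the path expansion of \cite{SZ}. When $W$ has zero diagonal,
\begin{equation}\label{paths}
G_U(i,j)=\sum\frac{W_{x_0,x_1}\cdots W_{x_{n-1},x_n}}{(2\beta_{x_0})\cdots(2\beta_{x_n})},
\end{equation}
where the sum runs over all paths $i=x_0,\dots,x_n=j$ in $U$. In particular $G_U(i,j)$ is non-negative and increases with $U$, and $\check\cN$ is connected whenever $\cN$ is.

\section{Preliminary lemmas}\label{s:prel}

In Lemmas \ref{MY} to \ref{mono}, $\cN$ is a connected network with deterministic weights. The first lemma is the discrete Matsumoto--Yor property of \cite[Proposition 2.4(iii)]{RS}, which holds on any graph \cite{Rap}.

\begin{lem}\label{MY}
Let $v\in V$, $U=V\setminus\{v\}$ and $C_v=\eta_v+W_{v,U}G_U\eta_U>0$. Then $\psi(v)=G(v,v)C_v$, and the law of $\psi(v)$ given $\beta_U$ is $IG(1,C_v)$. In particular $\E[\psi(v)]=1$ and $\E[\psi(v)^t]=\E[\psi(v)^{1-t}]$.
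\end{lem}

\begin{proof}
The network $\check\cN$ has one vertex, and $\check\eta=C_v$. For a network with one vertex, the substitution $x=\eta/H$ in \eqref{nu} gives the law $IG(1,\eta)$.
\end{proof}

The second lemma is the one-dimensional factorization, stated for a single edge.

\begin{lem}\label{leaf}
Let $v\in V$ be a leaf, attached to $j\in V\cup\{\delta\}$ with weight $w$. Then the restriction of $\psi$ to $V\setminus\{v\}$ has the law of $\psi^{\cN\setminus\{v\}}$. Moreover $\psi(v)=A\psi(j)$, where $A\sim IG(1,w)$ is independent of this restriction.
\end{lem}

\begin{proof}
Apply Proposition \ref{restr} with $U=\{v\}$. By (i), $A=w/H(v,v)$ has law $IG(1,w)$. The network $\check\cN$ differs from $\cN\setminus\{v\}$ by at most one diagonal entry, so the law of its field does not depend on $\beta_v$. Finally, \eqref{schur} reads $\psi(v)=A\psi(j)$.
\end{proof}

Lemma \ref{merge} and Lemma \ref{mono}(i) below are forms of the monotonicity theorem of \cite{Pou}.

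\begin{lem}\label{merge}
Let $\bar\cN$ be obtained by merging a set $S\subset V$ into one vertex. View its field $\bar\psi$ as a function on $V$ which is constant on $S$. Then $\bar\psi\cx\psi$.
\end{lem}

\begin{proof}
Suppose first that $S=V$. Put $c=\langle\eta,\mathbf 1\rangle$ and $X=\langle\eta,\psi\rangle/c$. For $t\geq1$, the density of $\nu_V^{W,t\eta}$ with respect to $\nu_V^{W,\eta}$ is $\exp(-c(t^2-1)X/2+c(t-1))$. The measure $\nu_V^{W,t\eta}$ has mass $1$, and by Lemma \ref{MY} each coordinate of $tG\eta$ has mean $1$ under it. Hence
$$\E\big[e^{-c(t^2-1)X/2}\big]=e^{-c(t-1)},\qquad\E\big[\psi(i)e^{-c(t^2-1)X/2}\big]=t^{-1}e^{-c(t-1)}.$$
By the first identity, the law of $X$ depends only on $c$, so it is the law of $\bar\psi$. By the second, $\E[\psi(i)\mid X]$ does not depend on $i$. Since $X$ is a weighted average of the $\psi(i)$, we get $\E[\psi(i)\mid X]=X$. Jensen's inequality gives the claim.

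In general let $U=V\setminus S$. By Proposition \ref{restr}(i), $\beta_U$ has the same law in both networks. Given $\beta_U$, the reduced network of $\bar\cN$ is obtained by merging all the vertices of $\check\cN$. So $\bar\psi_S\cx\psi_S$ conditionally on $\beta_U$. By \eqref{schur}, the two fields are the images of $\bar\psi_S$ and $\psi_S$ under the same affine map.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transport}]
Replace each $v\in B$ by several leaves $v_j$, one for each edge $(v,j)$, where $v_j$ is attached to $j$ with weight $W_{v,j}$. The new network is connected. By Lemma \ref{leaf}, its field at $v_j$ is $A_{v,j}\psi^{\cN\setminus B}(j)$, with the stated independence. Merging the leaves which come from the same vertex gives back $\cN$. Apply Lemma \ref{merge} once for each $v$, and take the linear combination with coefficients $\sigma_{v,j}$.
\end{proof}

\begin{lem}\label{mono}
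\begin{enumerate}[(i)]
\item If $\cN'$ is a connected subnetwork of $\cN$ with vertex set $V'$, then $\psi^{\cN}_{V'}\cx\psi^{\cN'}$.
\item If $\cN'$ is obtained by identifying the vertices outside $U\subset V$ with $\delta$, then $\psi^{\cN'}\cx\psi^{\cN}_U$.
\item Let $v\in U\subset V$, with $\eta_U=0$ and $\cN\setminus U$ connected. Put $P(k)=(G_UW_{U,U^c})(v,k)$. Then
$$\psi^{\cN}(v)\cx\sum_{k\in U^c}P(k)\,\psi^{\cN\setminus U}(k),$$
where $\psi^{\cN\setminus U}$ is independent of $P$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose first that $V'=V$. For each edge $\{i,j\}$, with $i\in V$, whose weight is larger in $\cN$ than in $\cN'$, add to $\cN'$ a leaf attached to $j$ whose weight is the difference. By Lemma \ref{leaf}, the law of the field on $V$ is unchanged. Merging each new leaf with the corresponding $i$ produces $\cN$, so Lemma \ref{merge} applies. In general, first lower the weights of $\cN$ so that only $\cN'$ remains, together with a forest attaching $V\setminus V'$ to $V'\cup\{\delta\}$. Then remove this forest leaf by leaf.

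(ii) Given $\beta_U$, the vector $\psi_{U^c}$ has mean $\mathbf 1$. So $\E[\psi_U\mid\beta_U]=G_U\hat\eta$ by \eqref{schur}, and this has the law of $\psi^{\cN'}$.

(iii) By \eqref{schur}, $\psi(v)=\sum_kP(k)\psi(k)$. Condition on $\beta_U$ and apply (i) to $\check\cN$ and its subnetwork $\cN\setminus U$.
\end{proof}

\begin{lem}\label{crit}
Let $\Z^d$ carry random positive weights. Let $\HH\ni0$ be an infinite connected subgraph, carrying positive weights which are no larger. Suppose that, for some $q>1$, the fields of the graph $\HH$ satisfy $\sup_{\Lambda\subset\HH\text{ finite}}\E[\psi^\Lambda(0)^q]<\infty$. Then the VRJP on $\Z^d$ is a.s.\ transient.
\end{lem}

\begin{proof}
Let $\Lambda_n=[-n,n]^d\cap\Z^d$. The network of $\Lambda_n\cap\HH$ in $\HH$ is a connected subnetwork of the network of $\Lambda_n$ in $\Z^d$. By Lemmas \ref{MY} and \ref{mono}(i), $\E[\psi^{\Lambda_n}(0)^{1-q}]=\E[\psi^{\Lambda_n}(0)^q]$ is bounded. By Fatou's lemma the limit of $\psi^{\Lambda_n}(0)$ is a.s.\ positive. Apply Proposition \ref{known}(iii) to almost every realization of the weights.
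\end{proof}

\section{Proof of the results of section \ref{sub:unit}}\label{s:three}

\textbf{Strategy of the proof:} We remove the layers of a half-space of $\Z^3$ one at a time, and we use Proposition \ref{transport} to move a unit mass along a flow of finite energy. Each move creates a centered error. The variance of this error is again controlled by the energy of a flow, so the estimate can be closed by induction. For exponential weights we have $\E[1/W_e]=\infty$, so each move has to avoid the weak edges. It will follow the prescribed flow only on average.

\medskip
Let $\HH_n=\{x\in\Z^3:x_1+x_2+x_3\geq n\}$ and $\LL_n=\HH_n\setminus\HH_{n+1}$. The edges of $\HH_n$ are the pairs $(v,v+e_j)$ with $v\in\HH_n$ and $j\in\{1,2,3\}$. A \emph{flow} on $\HH_n$ is a family of real numbers $\theta(v,j)$, indexed by these edges, such that
$$\sum_j\theta(y-e_j,j)=\sum_j\theta(y,j)\qquad\text{for all }y\in\HH_{n+1}.$$
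Its \emph{source} is the function $\lambda(v)=\sum_j\theta(v,j)$ on $\LL_n$, and its \emph{energy} is $\mathcal E(\theta)=\sum_{v,j}\theta(v,j)^2$.

\begin{lem}\label{flows}
\begin{enumerate}[(i)]
\item For $x\in\LL_n$, there is a flow on $\HH_n$ with source $\mathbf 1_x$ and energy $g/3<0.51$.
\item For $v\in\LL_{n-1}$ and $r\in\R^3$ with $\sum_jr_j=0$, there is a flow on $\HH_n$ with source $\sum_jr_j\mathbf 1_{v+e_j}$ and energy at most $0.41|r|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $n=0$. Identify each layer with $\Z^2$ through the first two coordinates. Write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$, and let $\int$ denote the average over $k\in[-\pi,\pi]^2$. Put
$$\omega_1=e^{ik_1},\quad\omega_2=e^{ik_2},\quad\omega_3=1,\quad\phi=\frac{\omega_1+\omega_2+\omega_3}3,\quad\rho=\sqrt{1-|\phi|^2},\quad z=\frac\phi{1+\rho}.$$
Then $\rho>0$ for $k\neq0$, and
$$z\bar\phi=1-\rho,\qquad\phi-z=\rho z,\qquad1-|z|^2=\frac{2\rho}{1+\rho},\qquad\sum_j|1-z\bar\omega_j|^2=\frac{6\rho^2}{1+\rho}.$$
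Given a finitely supported $\lambda$, define $\theta(\cdot,j)$ on $\LL_l$, for $l\geq0$, by its Fourier transform
$$\hat\theta_{l,j}=\frac{1-z\bar\omega_j}{3\rho}\,z^l\hat\lambda .$$
This function is bounded, and it is conjugated by $k\mapsto-k$, so $\theta$ is well defined and real. We have $\sum_j\hat\theta_{l,j}=z^l\hat\lambda$ and $\sum_j\omega_j\hat\theta_{l,j}=z^{l+1}\hat\lambda$. Hence $\theta$ is a flow with source $\lambda$. Parseval's identity and a geometric sum give
$$\mathcal E(\theta)=\int\frac{|\hat\lambda|^2}{3\rho}.$$

(i) Here $|\hat\lambda|=1$, and $\int\rho^{-1}=\sum_{l\geq0}\binom{2l}l4^{-l}\int|\phi|^{2l}$. The term of index $l$ is the probability that the simple random walk on $\Z^3$ is at $0$ at time $2l$. Indeed, it must make $l$ steps up and $l$ steps down, and its first two coordinates then have characteristic function $\phi^l\bar\phi^l$. So $\mathcal E(\theta)=g/3$.

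(ii) Since $\sum_jr_j=0$, we have
$$|\hat\lambda|^2=-\sum_{i<j}r_ir_j|\omega_i-\omega_j|^2,\qquad-\sum_{i<j}r_ir_j=\frac{|r|^2}2.$$
The three integrals $\int|\omega_i-\omega_j|^2/(3\rho)$ are equal. Indeed, they involve only the ratios of the $\omega_j$, which are distributed as the ratios of three independent uniform points of the unit circle. As $\sum_{i<j}|\omega_i-\omega_j|^2=9\rho^2$, each of them equals $\int\rho\leq(\int\rho^2)^{1/2}=\sqrt{2/3}<0.82$.
\end{proof}

\begin{lem}\label{split}
Let $W_1,W_2,W_3$ be independent with law $\mathrm{Gamma}(1)$. Let $\theta\in\R^3$, and write $\theta_j=\mu+t_j$ with $\sum_jt_j=0$. There is a function $\sigma=\sigma(\theta,W)\in\R^3$ such that $\sum_j\sigma_j=\sum_j\theta_j$, $\E[\sigma]=\theta$ and
$$\E\Big[\sum_j\frac{\sigma_j^2}{W_j}\Big]=\frac92\mu^2+\frac{11}8|t|^2,\qquad\E\big[|\sigma-\theta|^2\big]=\frac32\mu^2+\frac7{12}|t|^2.$$
\end{lem}

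\begin{proof}
Let $S=\sum_jW_j$, $p_j=W_j/S$ and $\bar t=\sum_jp_jt_j$. Define
$$\sigma_j=3\mu\,p_j+(S+1)\,p_j\,(t_j-\bar t).$$
Clearly $\sum_j\sigma_j=3\mu$. The variable $S\sim\mathrm{Gamma}(3)$ is independent of $p$, and
$$\E[S^{-1}]=\tfrac12,\qquad\E[S]=3,\qquad\E[S^2]=12,\qquad\E\big[p_1^{k_1}p_2^{k_2}p_3^{k_3}\big]=\frac{2\,k_1!\,k_2!\,k_3!}{(k_1+k_2+k_3+2)!}.$$
Thus $\E[p_j(t_j-\bar t)]=t_j/3-t_j/12=t_j/4$. This gives $\E[\sigma]=\theta$ and $\E[\sum_jp_j(t_j-\bar t)^2]=|t|^2/4$. The first formula then follows from
$$\sum_j\frac{\sigma_j^2}{W_j}=\frac{9\mu^2}S+\frac{(S+1)^2}S\sum_jp_j(t_j-\bar t)^2,\qquad\E\Big[\frac{(S+1)^2}S\Big]=\frac{11}2 .$$

For the second formula, note that $\E[\sum_jp_j^2(t_j-\bar t)]=0$, because it is a symmetric linear function of $t$. A quadratic form with diagonal entries $x$ and off-diagonal entries $y$ takes the value $(x-y)|t|^2$ at $t$. Therefore
$$\E\Big[\sum_jp_j^2t_j^2\Big]=\frac{|t|^2}6,\qquad\E\Big[\sum_jp_j^2t_j\bar t\Big]=\frac{6-2}{60}|t|^2,\qquad\E\Big[\sum_jp_j^2\bar t^{\,2}\Big]=\frac{32-14}{360}|t|^2,$$
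so that $\E[\sum_jp_j^2(t_j-\bar t)^2]=(\frac16-\frac2{15}+\frac1{20})|t|^2=|t|^2/12$. Since $\E[(S+1)^2]=19$, we obtain $\E[|\sigma|^2]=\frac92\mu^2+\frac{19}{12}|t|^2$. It remains to subtract $|\theta|^2=3\mu^2+|t|^2$.
\end{proof}

Now give the edges of $\HH_0$ independent $\mathrm{Gamma}(1)$ weights. Fix $K\geq0$. For $n\geq0$, let
$$\Lambda_n=\{x\in\HH_n:x_1,x_2,x_3\leq K\},$$
and let $\psi_n$ be the field of the finite set $\Lambda_n$ in the graph $\HH_n$.

\begin{lem}\label{thomson}
For every $n\geq0$ and every flow $\theta$ on $\HH_n$ with source $\lambda$,
$$\E\Big[\Big(\sum_{v\in\LL_n}\lambda(v)\big(\psi_n(v)-1\big)\Big)^2\Big]\leq50\,\mathcal E(\theta).$$
\end{lem}

\begin{proof}
The sum has finitely many non-zero terms, and none if $n>3K$. We argue by downward induction, so assume the statement for $n+1$.

\textbf{Step 1: Removing a layer.} Let $B=\Lambda_n\cap\LL_n$. A vertex of $\LL_n\setminus B$ has a coordinate larger than $K$, so it has no neighbour in $\Lambda_{n+1}$. Hence deleting $B$ leaves exactly the network of $\Lambda_{n+1}$ in $\HH_{n+1}$.

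For $v\in B$, let $\sigma_v\in\R^3$ be given by Lemma \ref{split}, applied to $\theta_v=\theta(v,\cdot)$ and to the weights $W_{v,j}$ of the edges $(v,v+e_j)$. Let $\theta'$ be the restriction of $\theta$ to $\HH_{n+1}$. It is a flow with source $\lambda'(y)=\sum_j\theta(y-e_j,j)$. Proposition \ref{transport}, applied conditionally on the weights, gives
\begin{equation}\label{step}
\sum_{v\in\LL_n}\lambda(v)\big(\psi_n(v)-1\big)\ \cx\ \sum_{y\in\LL_{n+1}}\lambda'(y)\big(\psi_{n+1}(y)-1\big)+\sum_{v\in B}\xi_v,
\end{equation}
where
$$\xi_v=\sum_j\big(\sigma_{v,j}A_{v,j}-\theta(v,j)\big)\psi_{n+1}(v+e_j).$$
The families $(W_{v,j},A_{v,j})_j$, for $v\in B$, are independent of each other and of $\psi_{n+1}$. Given $\psi_{n+1}$, the $\xi_v$ are therefore independent and centered. So the second moment of the left side of \eqref{step} is at most $50\,\mathcal E(\theta')+\sum_v\E[\xi_v^2]$. It suffices to prove that $\E[\xi_v^2]\leq50|\theta_v|^2$.

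\textbf{Step 2: The variance of one error.} Put $r=\sigma_v-\theta_v$. Since $\sum_jr_j=0$,
$$\xi_v=\sum_j\sigma_{v,j}(A_{v,j}-1)\psi_{n+1}(v+e_j)+\sum_jr_j\big(\psi_{n+1}(v+e_j)-1\big).$$
Given the weights and $\psi_{n+1}$, the second sum is constant. The first sum is then centered, with variance $\sum_j\sigma_{v,j}^2\psi_{n+1}(v+e_j)^2/W_{v,j}$.

The induction hypothesis and Lemma \ref{flows}(i) give
$$\E[\psi_{n+1}(v+e_j)^2]\leq1+50\times0.51=26.5.$$
As $r$ is independent of $\psi_{n+1}$, the induction hypothesis and Lemma \ref{flows}(ii) bound the second moment of the second sum by $20.5\,\E[|r|^2]$. Write $\theta_v=\mu\mathbf 1+t$ as in Lemma \ref{split}. Then
\begin{align*}
\E[\xi_v^2]&\leq26.5\Big(\frac92\mu^2+\frac{11}8|t|^2\Big)+20.5\Big(\frac32\mu^2+\frac7{12}|t|^2\Big)\\
&\leq150\mu^2+49|t|^2\ \leq\ 50|\theta_v|^2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
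Lemmas \ref{flows}(i) and \ref{thomson} give $\E[\psi_0(0)^2]\leq26.5$ for every $K$. Every finite $\Lambda\subset\HH_0$ is contained in $\Lambda_0$ when $K$ is large, so $\E[\psi^\Lambda(0)^2]\leq26.5$ by Lemma \ref{mono}(ii). View $\HH_0$ as a subgraph of $\Z^d$. Since $a_e\geq1$, independent $\mathrm{Gamma}(a_e)$ weights can be coupled so as to dominate independent $\mathrm{Gamma}(1)$ weights. Lemma \ref{crit} and Proposition \ref{known}(i) finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vrjp}]
Repeat the proof of Lemma \ref{thomson} with all weights equal to $w$, with $\sigma_v=\theta_v$, and with $c=1/(w-g/3)$ in place of $50$. Now $r=0$, and Step 2 becomes $\E[\xi_v^2]\leq(1+cg/3)|\theta_v|^2/w=c|\theta_v|^2$. Hence $\E[\psi^\Lambda(0)^2]\leq1+cg/3$ for every finite $\Lambda\subset\HH_0$, and Lemma \ref{crit} applies.
\end{proof}

\section{Study of $\psi$ on a regular tree}\label{s:tree}

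Let $T$ be the tree with root $o$ in which each vertex has $b\geq2$ children. Its edges carry independent copies of a positive weight $w$. For $k\neq o$, let $\bar k$ be the parent of $k$ and let $w_k$ be the weight of $\{\bar k,k\}$. For $n\geq1$, let $T_n$ be the set of vertices of depth less than $n$, and let $\partial T_n$ be the set of those of depth $n$. In the network of $T_n$, put
$$P_n(k)=G(o,\bar k)\,w_k\quad(k\in\partial T_n),\qquad\Psi_n=\sum_kP_n(k)=\psi^{T_n}(o).$$

\begin{prop}\label{tree}
Assume that $b\,\E[I(w)]>1$, that $\E[w]<\infty$, and that $\E[w^{-s}]<\infty$ for some $s\in(0,1]$. Then $\sup_n\E[\Psi_n^{1+s}]<\infty$, and for every $q\in(1,1+s)$,
$$\E\Big[\sum_{k\in\partial T_n}P_n(k)^q\Big]\xrightarrow[n\to\infty]{}0.$$
\end{prop}

For constant weights, moment bounds on trees were obtained in \cite{Rap}. Step 1 below is the argument of Lyons and Pemantle \cite{LP}.

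\begin{proof}
Put $c_n(k)=P_n(k)/G(o,o)$ and $C_n=\sum_kc_n(k)$. Then $C_n$ is the quantity $C_o$ of Lemma \ref{MY}.

\textbf{Step 1: The limit of $\Psi_n$ is not a.s.\ zero.} Apply Proposition \ref{known}(ii) and Lemma \ref{leaf} to finite truncations of $T$, with $o$ in the role of $\delta$. They show that the jump chain of the VRJP on $T$ is the walk with conductances $w_k\Pi_k\Pi_{\bar k}$. Here $\Pi_k$ is the product of the $A_e$ along the path from $o$ to $k$, the pairs $(w_e,A_e)$ are i.i.d., and $A_e\sim IG(1,w_e)$ given $w_e$.

The function $t\mapsto\E[A_e^t]$ is convex and symmetric about $1/2$, so its minimum is $\E[I(w)]>1/b$. By the Cramér--Chernoff theorem, there is an $\ell$ such that $b^\ell\,\P(A_1\cdots A_\ell\geq1)>1$. Call a descending path of length $\ell$ \emph{good} if the product of its $A_e$ is at least $1$ and all its $A_e$ and $w_e$ are at least $\epsilon$. For small $\epsilon>0$, a given path is good with probability larger than $b^{-\ell}$.

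The vertices reached from $o$ by concatenating good paths then form a supercritical Galton--Watson tree. On survival, this tree a.s.\ carries a unit flow to infinity with square-summable values \cite{Ly}. An edge of $T$ lies on at most $b^\ell$ of these good paths, and the conductances along them are bounded below by a positive constant. So the VRJP on $T$ is transient with positive probability. By Proposition \ref{known}(iii), and since $\Psi_n^{1/2}$ is a supermartingale,
\begin{equation}\label{nondeg}
\inf_n\E[I(C_n)]=\inf_n\E[\Psi_n^{1/2}]>0 .
\end{equation}

\textbf{Step 2: A recursion.} Let $n\geq2$. For each child $i$ of $o$, let $G^{(i)}=G_U$, where $U$ consists of $i$ and its descendants in $T_n$. By Proposition \ref{restr}(i), the restrictions of $\beta$ to these $b$ sets are independent. The $i$-th one is the potential of a copy of the network of $T_{n-1}$, with an extra edge of weight $w_i$ from its root to $\delta$.

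For $k\in\partial T_n$ below $i$, cut the paths in \eqref{paths} at their last visit to $o$. This gives
$$c_n(k)=w_i\,G^{(i)}(i,i)\,c^{(i)}(k),\qquad\text{where }c^{(i)}(k)=\frac{G^{(i)}(i,\bar k)\,w_k}{G^{(i)}(i,i)}.$$
The vector $c^{(i)}$ depends only on the weights and the potential strictly below $i$. So it is a copy of $c_{n-1}$, independent of $w_i$. Let $C^{(i)}=\sum_kc^{(i)}(k)$. By Lemma \ref{MY}, given $(w_i,c^{(i)})$, the variable $(w_i+C^{(i)})G^{(i)}(i,i)$ has law $IG(1,w_i+C^{(i)})$. Thus $C_n$ is the sum of the i.i.d.\ variables $D_i=w_iG^{(i)}(i,i)C^{(i)}$, and \eqref{IG} yields
\begin{equation}\label{recur}
\E\big[D_i\mid w_i,c^{(i)}\big]\leq w_i,\qquad\E\Big[1+\frac1{D_i}\,\Big|\,w_i,c^{(i)}\Big]=\Big(1+\frac1{w_i}\Big)\Big(1+\frac1{C^{(i)}}\Big).
\end{equation}

\textbf{Step 3: The moment bound.} Put $Y_n=1+1/C_n$ and, for $n\geq2$, $Y_n'=1+1/D_1$. Since $C_n\geq\max_iD_i$, we have $\P(Y_n>y)\leq\P(Y_n'>y)^b$. Let
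$$\zeta=\lim_{y\to\infty}\sup_n\P(Y_n>y).$$
Then $\zeta<1$ by \eqref{nondeg}. By \eqref{recur} and Markov's inequality, for every $R>0$,
$$\P(Y_n'>y)\leq\P(Y_{n-1}>R)+\P(1+1/w>R)+R^2/y.$$
Letting $y\to\infty$ and then $R\to\infty$ gives $\zeta\leq\zeta^b$. Hence $\zeta=0$, and both $(Y_n)$ and $(Y_n')$ are tight. Next, by \eqref{recur} and Jensen's inequality,
$$\E[Y_n^s]\leq R^s+\int_{R^s}^\infty\P\big((Y_n')^s>x\big)^2dx\leq R^s+\P(Y_n'>R)\,\E[(1+1/w)^s]\,\E[Y_{n-1}^s].$$
For large $R$, the coefficient of $\E[Y_{n-1}^s]$ is at most $1/2$ for all $n$. Also $\E[Y_1^s]\leq\E[(1+1/w)^s]<\infty$. So $\E[Y_n^s]$ is bounded. By Lemma \ref{MY} and \eqref{jensen}, $\E[\Psi_n^{1+s}]\leq\E[Y_n^s]$.

\textbf{Step 4: No leaf dominates.} Let $X_n=\max_kc_n(k)/C_n$ and $X^{(i)}=\max_kc^{(i)}(k)/C^{(i)}$, so that $X_n=\max_iX^{(i)}D_i/C_n$. For $\epsilon\in(0,1)$, the event $D_1>(1-\epsilon)C_n$ implies $\epsilon D_1>(1-\epsilon)D_2$. By \eqref{recur},
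$$\P\big(D_1>(1-\epsilon)C_n\mid c^{(1)}\big)\leq\P(D_2<\sqrt\epsilon)+\frac{\sqrt\epsilon\,\E[w]}{1-\epsilon}.$$
By the tightness of $(Y_n')$, we can fix $\epsilon$ so that this is at most $1/(2b)$ for all $n$. Then, for $x>0$,
$$\P(X_n>x)\leq b\,\P\Big(X_{n-1}>\frac x{1-\epsilon}\Big)+\frac12\P(X_{n-1}>x).$$
So $f(x)=\limsup_n\P(X_n>x)$ satisfies $f(x)\leq2b\,f(x/(1-\epsilon))$. As $f$ vanishes on $[1,\infty)$, it vanishes on $(0,\infty)$. Thus $X_n\to0$ in probability. Finally $\sum_kP_n(k)^q\leq\Psi_n^qX_n^{q-1}$, and the expectation of the right side tends to $0$ by Step 3 and Hölder's inequality.
\end{proof}

\section{Proof of the asymptotic results on $a_c(d)$}\label{s:high}

Integrating the first expression in \eqref{defI}, we find
\begin{equation}\label{kappa}
\kappa:=\int_0^\infty I(x)\frac{e^{-x}}x\,dx=\frac1{\sqrt2}\int_\R\frac{du}{\sqrt{\cosh u}}=\frac{\Gamma(1/4)^2}{2\sqrt\pi}.
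\end{equation}
Theorem \ref{thm2} states that $d\,a_c(d)\to1/(2\kappa)$.

\subsection{The lower bound}

\begin{lem}\label{saw}
In a connected network with deterministic weights,
$$\E[\psi(v)^{1/2}]\leq\sum_\gamma\prod_{e\in\gamma}I(W_e),$$
where $\gamma$ runs over the self-avoiding paths from $v$ to $\delta$.
\end{lem}

\begin{proof}
Let $V'$ be the set of vertices joined to $\delta$ by a path which avoids $v$, and let $\cN'$ be the subnetwork induced on $V'$. By Lemma \ref{MY} and the subadditivity of $I$,
$$\E[\psi(v)^{1/2}]=\E[I(C_v)]\leq I(\eta_v)+\sum_{j\in V'}\E\Big[I\big(W_{v,j}(G_{V'}\eta_{V'})(j)\big)\Big].$$
Let $\tilde\cN$ be obtained from $\cN'$ by attaching a leaf $v_j$ of weight $W_{v,j}$ to each neighbour $j\in V'$ of $v$. The law of $\beta_{V'}$ is the same in $\cN$ and in $\tilde\cN$. In $\tilde\cN$, the expansion \eqref{paths} gives $C_{v_j}\geq W_{v,j}(G_{V'}\eta_{V'})(j)$. By Lemmas \ref{MY} and \ref{leaf}, the term of index $j$ is therefore at most
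$$\E[I(C_{v_j})]=\E\big[\psi^{\tilde\cN}(v_j)^{1/2}\big]=I(W_{v,j})\,\E\big[\psi^{\cN'}(j)^{1/2}\big].$$
The lemma follows by induction on $|V|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rec} and of the lower bound in Theorem \ref{thm2}]
Apply Lemma \ref{saw} to $\Lambda=[-n,n]^d\cap\Z^d$, separating parallel edges to $\delta$ by subadditivity, and average over the weights. We get
$$\E[\psi^\Lambda(0)^{1/2}]\leq\sum_{k>n}2d(2d-1)^{k-1}J(a)^k.$$
This tends to $0$ if $(2d-1)J(a)<1$, and Proposition \ref{known} then gives recurrence. By dominated convergence, $J(a)/a\to\kappa$ as $a\to0$. So if $\alpha<1/(2\kappa)$, the walk with $a=\alpha/d$ is recurrent for large $d$.
\end{proof}

\subsection{The upper bound}

\textbf{Strategy of the proof:} We use most of the coordinates to find, near the origin, a tree which satisfies the assumptions of Proposition \ref{tree}. This tree breaks a unit mass into small pieces. The remaining coordinates carry each piece to infinity, with a total error which is a small multiple of the quantity to be bounded.

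\medskip
Fix $\alpha>1/(2\kappa)$, and give $\Z^d$ independent $\mathrm{Gamma}(a)$ weights with $a=\alpha/d$. We first choose some constants which do not depend on $d$. Take $\varepsilon\in(0,1/2)$ such that $\alpha'=(1-2\varepsilon)\alpha>1/(2\kappa)$. For $b\geq2$, put $\tau=2\alpha'/b$, and let $w$ be the largest point of a Poisson process on $(0,\infty)$ with intensity $\tau x^{-1}e^{-x}dx$. By monotone convergence and \eqref{kappa},
$$b\,\E[I(w)]=2\alpha'\int_0^\infty I(x)\frac{e^{-x}}x\exp\Big(-\tau\int_x^\infty\frac{e^{-y}}y\,dy\Big)dx\xrightarrow[b\to\infty]{}2\alpha'\kappa>1.$$
Fix $b$ such that $b\,\E[I(w)]>1$. Put $s=\min(1,\tau,\varepsilon\alpha)/2$ and $q=1+s/2$. Since $\E[w]\leq\tau$ and $\P(w\leq x)=O(x^\tau)$, Proposition \ref{tree} applies. Finally, fix an integer $r$ with $(r-1)(q-1)>2$.

Let $m$ be the largest multiple of $r$ which is at most $\varepsilon d$, and take $d$ large enough that $m\geq\varepsilon d/2$. Write $\Z^d=\Z^{d-m}\times\Z^m$, and let $f_1,\dots,f_m$ be the unit vectors of the second factor. From now on, $\HH_n$ is the subgraph induced on the points whose last $m$ coordinates sum to at least $n$, and $\LL_n=\HH_n\setminus\HH_{n+1}$. With fields taken in the graph $\HH_0$, put
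$$M_h=\sup\big\{\|\psi^\Lambda(0)\|_q:\ \Lambda\subset\HH_0\setminus\HH_h\text{ finite}\big\}.$$
The sequence $(M_h)$ is non-decreasing, and $M_0=1$.

\begin{lem}\label{vertical}
There is a constant $C_*$, depending only on $\alpha,\varepsilon,q,r$, with the following property. Let $h\geq1$, and let $\Lambda\subset\HH_1\setminus\HH_h$ and $B\subset\Z^{d-m}\times\{0\}$ be finite. Let $\cN_B$ be the network of $\Lambda$ in $\HH_1$, to which we add the vertices $v\in B$ and the edges $(v,v+f_j)$. Then for every $\lambda:B\to\R_+$,
$$\E\Big[\Big|\sum_{v\in B}\lambda(v)\big(\psi^{\cN_B}(v)-1\big)\Big|^q\Big]\leq C_*M_{h-1}^q\sum_{v\in B}\lambda(v)^q .$$
\end{lem}

\begin{proof}
We may assume that $M_{h-1}<\infty$. Put $B_0=B$, $\lambda_0=\lambda$ and $\psi_0=\psi^{\cN_B}$. For $n\geq1$, let $B_n=\Lambda\cap\LL_n$, let $\psi_n$ be the field of $\Lambda\cap\HH_n$ in $\HH_n$, and let
$$\lambda_n(y)=\frac1m\sum_{j:\,y-f_j\in B_{n-1}}\lambda_{n-1}(y-f_j).$$
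Set $Z_n=\sum_{v\in B_n}\lambda_n(v)(\psi_n(v)-1)$, so that $Z_h=0$.

Let $0\leq n<h$. By Lemma \ref{mono}(i), we may delete from the network of $\psi_n$ all edges which touch $\LL_n$, except the edges $(v,v+f_j)$ with $v\in B_n$. Call their weights $W_{v,j}$, and put $S_v=\sum_jW_{v,j}$ and $p_{v,j}=W_{v,j}/S_v$. Proposition \ref{transport} with $\sigma_{v,j}=\lambda_n(v)p_{v,j}$ gives
$$Z_n\cx Z_{n+1}+\sum_{v\in B_n}\lambda_n(v)\xi_v,\qquad\xi_v=\sum_j\Big(p_{v,j}A_{v,j}-\frac1m\Big)\psi_{n+1}(v+f_j).$$
Given $\psi_{n+1}$, the $\xi_v$ are independent and centered. For $1<q\leq2$ we have
$$|x+y|^q\leq|x|^q+q\,\mathrm{sgn}(x)|x|^{q-1}y+2|y|^q.$$
Adding the $\xi_v$ one at a time, as in the von Bahr--Esseen inequality \cite{vBE}, we obtain
\begin{equation}\label{vbe}
\E[|Z_n|^q]\leq\E[|Z_{n+1}|^q]+2\sum_{v\in B_n}\lambda_n(v)^q\,\E[|\xi_v|^q].
\end{equation}

By translation invariance, $\|\psi_{n+1}(v+f_j)\|_q\leq M_{h-1}$. Conditioning on $(p_{v,j},A_{v,j})_j$ and using Minkowski's inequality, we get
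$$\|\xi_v\|_q\leq(1+\|R_v\|_q)M_{h-1},\qquad\text{where }R_v=\sum_jp_{v,j}A_{v,j}.$$
Given the weights, $R_v$ has mean $1$ and second moment $1+1/S_v$. By \eqref{jensen},
$$\E[R_v^q]\leq1+\E[S_v^{1-q}]=1+\frac{\Gamma(ma+1-q)}{\Gamma(ma)}.$$
This is bounded uniformly in $d$, because $ma\in[\varepsilon\alpha/2,\varepsilon\alpha]$ and $q-1\leq\varepsilon\alpha/4$.

Let $\pi_n$ be the law of a sum of $n$ independent uniform elements of $\{f_1,\dots,f_m\}$. The function $\lambda_n$ is supported on the disjoint sets $x+(\{0\}\times\Z^m)$, $x\in B$, and $\lambda_n(x+y)\leq\lambda(x)\pi_n(y)$. Hence
$$\sum_v\lambda_n(v)^q\leq(\max\pi_n)^{q-1}\sum_{x\in B}\lambda(x)^q.$$
Group the $m$ directions into $r$ classes of equal size. Then $\max\pi_n$ is at most the largest atom of a multinomial law with $n$ trials and $r$ equally likely outcomes. This atom is at most $c_r(n+1)^{-(r-1)/2}$, where $c_r$ depends only on $r$. By the choice of $r$, summing \eqref{vbe} over $n$ proves the lemma.
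\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm2}]
By Proposition \ref{tree}, we can fix $n$, independent of $d$, such that
\begin{equation}\label{choice}
C_*\,\E\Big[\sum_kP_n(k)^q\Big]\leq2^{-q}.
\end{equation}

\textbf{Step 1: Embedding the tree.} Realize the weight of each edge $e$ of $\Z^{d-m}\times\{0\}$ as the sum of all the points of $b$ independent Poisson processes $\Xi_{e,1},\dots,\Xi_{e,b}$, each with intensity $(a/b)x^{-1}e^{-x}dx$. Let $D=\lceil2(1-2\varepsilon)d\rceil$. Mark each point independently with probability $\tau b/(Da)\leq1$.

We place the vertices of $T_n\cup\partial T_n$ in $\Z^{d-m}\times\{0\}$ in breadth-first order, starting with $o$ at $0$. To place the $i$-th child of a vertex located at $x$, choose by a fixed rule $D$ edges $\{x,x\pm e_l\}$ such that the coordinate $l\leq d-m$ is not used by any edge placed so far. This is possible for large $d$, since the size of the tree does not depend on $d$. Take the largest marked point of the processes $\Xi_{e,i}$ on these $D$ edges. It defines the weight of the new tree edge, and the child is placed at the other end of the edge which carries it.

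Each candidate $x\pm e_l$ has a non-zero $l$-th coordinate, so it differs from all the vertices placed before. Hence the embedding is injective, and no process $\Xi_{e,i}$ is examined twice. The weights of the tree are therefore independent copies of $w$. Each of them is at most the weight of the corresponding edge of $\Z^d$.

\textbf{Step 2: Closing the estimate.} Let $h\geq1$ and let $\Lambda\subset\HH_0\setminus\HH_h$ be finite. By Lemma \ref{mono}(ii), in order to bound $\|\psi^\Lambda(0)\|_q$ we may enlarge $\Lambda$ so that it contains the ball of radius $n$ in $\Z^{d-m}\times\{0\}$.

Let $U$ and $B$ be the images of $T_n$ and $\partial T_n$, and let $\cN_B$ be as in Lemma \ref{vertical} for the set $\Lambda\cap\HH_1$. The union of $\cN_B$ and of the weighted tree is a connected subnetwork of the network of $\Lambda$. In this subnetwork, by Proposition \ref{restr}(i), $\beta_U$ has the law of the potential of the network of $T_n$. Apply parts (i) and (iii) of Lemma \ref{mono}, conditionally on the weights and on the embedding. We get
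$$\psi^\Lambda(0)\cx\sum_{k\in B}P_n(k)\psi^{\cN_B}(k)=\Psi_n+\sum_{k\in B}P_n(k)\big(\psi^{\cN_B}(k)-1\big).$$
The embedding examined no edge of $\cN_B$. So Lemma \ref{vertical} applies conditionally on $(B,P_n)$. With \eqref{choice}, it gives $\|\psi^\Lambda(0)\|_q\leq\|\Psi_n\|_q+M_{h-1}/2$. Therefore
$$M_h\leq\|\Psi_n\|_q+\tfrac12M_{h-1},$$
and by induction $M_h\leq2\|\Psi_n\|_q<\infty$ for all $h$.

By Lemma \ref{crit} and Proposition \ref{known}(i), the ERRW with $a=\alpha/d$ is a.s.\ transient for all large $d$. Since $\alpha>1/(2\kappa)$ was arbitrary, Theorem \ref{thm2} follows.
\end{proof}

\end{document}
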